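\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}
\newcommand{\N}{\mathcal N}
\newcommand{\Eis}{\mathcal E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ab}{\lvert\cdot\rvert}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tran}{Tran}

\title{The standard sign conjecture for Shimura varieties of classical type}
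\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Grothendieck's K\"unneth conjecture predicts that the projectors of the cohomology of a smooth projective variety onto its graded pieces are algebraic. The sign conjecture asks this only for the sum of the even projectors. It is the part needed to correct the commutativity constraint on motives (\cite[5.1.3, 6.1.2.1]{An}). We work over a subfield $\Bbbk$ of $\C$, with Betti cohomology.

\begin{conjecture}
For every homological motive $M$, the operator $(-1)^{\deg}$ on $H^*(M)$ is induced by an endomorphism of $M$.
\end{conjecture}

This property passes to direct sums, direct factors and Tate twists. We say that a Chow motive has it if its homological image does.

Morel and Suh \cite{MS} proved the conjecture for the intersection motives of simple PEL Shimura varieties, under a hypothesis (C$'$). That hypothesis consists of Arthur's conjectures, with two complements, for some group between the group of the datum and its derived group. The purpose of this paper is to remove (C$'$), and to go beyond PEL type.

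Let $(\G,\mathcal X)$ be a Shimura datum whose reflex field is contained in $\Bbbk$, and let $S^K$ be its Shimura variety at a neat level $K$. We call the datum \emph{classical} if no simple factor of $\G^{\ad}$ is of type $E_6$, $E_7$ or trialitarian $D_4$. All data of abelian type are classical, hence so are all data of Hodge or PEL type. Many data of type $D$ that are not of abelian type are classical too.

\begin{theorem}\label{thA}
If $(\G,\mathcal X)$ is classical and $S^K$ is projective, then the motive of $S^K$ satisfies the sign conjecture.
\end{theorem}

For noncompact varieties we use the intersection motives of Wildeshaus \cite{W}. His standing assumption $(+)$ is that the connected center of $\G$ is isogenous to the product of a $\Q$-split torus and an $\R$-anisotropic torus. It holds for all data of Hodge type. Let $f:Y\to S^K$ be a Kuga variety, that is, a mixed Shimura variety which is a torsor under an abelian scheme over $S^K$; we allow $Y=S^K$. Every direct factor $\N$ of the relative motive $f_*\mathbf 1_Y$ then has an intersection motive $IM(S^K,\N)$.

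\begin{theorem}\label{thB}
If $(\G,\mathcal X)$ is classical and satisfies $(+)$, then every $IM(S^K,\N)$ satisfies the sign conjecture.
\end{theorem}

The motives with coefficients in \cite{MS} are sums of Tate twists of these, so the sign conjecture holds for all of them without (C$'$). We also obtain a statement about smooth projective varieties.

\begin{theorem}\label{thT}
Under the same assumptions, every smooth projective toroidal compactification of $S^K$, or of a Kuga variety over $S^K$, satisfies the sign conjecture.
\end{theorem}

As in \cite{MS}, these theorems follow from a statement about automorphic representations. Let $F$ be a totally real field, with ad\`ele ring $\A$. We consider three families of groups $G$ over $F$. Each is attached to a space $V$ over a division algebra $D$ with center $E$.
\begin{itemize}
\item[(U)] $E/F$ is a CM extension, $D$ has an involution of the second kind, $V$ is Hermitian, and $G$ is its unitary group.
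\item[(Sp)] $E=F$, and $V$ is symplectic over $D=F$ or Hermitian over a quaternion algebra $D$. The group $G$ is its isometry group.
\item[(GS)] $E=F$, and $V$ is quadratic over $D=F$ or skew-Hermitian over a quaternion algebra $D$. The group is $G=\GSpin(V)$. We exclude the split torus $\GSpin_2$.
\end{itemize}
Let $Z_\infty$ be the identity component of the central subgroup $F_\infty^\times$ in case (GS), and the trivial group otherwise. Let $K_\infty$ be the product of $Z_\infty$ and a maximal connected compact subgroup of $G(F_\infty)$.

\begin{theorem}\label{thC}
Let $G$ be one of these groups, not a torus, and assume that $G^{\der}(F_\infty)$ has a compact Cartan subgroup. Let $\pi,\pi'$ be discrete automorphic representations of $G(\A)$ with $\pi_f\simeq\pi'_f$, and let $W,W'$ be finite-dimensional representations of $G(F_\infty)/Z_\infty$. If
\[
H^n(\mathfrak g,K_\infty;\pi_\infty\otimes W)\ne0
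\quad\text{and}\quad
H^{n'}(\mathfrak g,K_\infty;\pi'_\infty\otimes W')\ne0,
\]
then $n\equiv n'\pmod 2$.
\end{theorem}

Morel and Suh derived this parity statement from Arthur's multiplicity formula. That route now stands as follows.
\begin{itemize}
\item For quasi-split symplectic, special orthogonal and unitary groups, the formula is due to Arthur \cite{A2} and Mok \cite{Mok}. It has become unconditional through \cite{MW2}, \cite{AGI} and the weighted fundamental lemma of Halleck-Dub\'e \cite{HD}. Arancibia, M\oe glin and Renard \cite{AMR} identified the cohomological real packets with those of Adams and Johnson \cite{AJ}.
\item There are formulas for certain inner forms or certain parameters, notably those of Ta\"\i bi \cite{T}, Kaletha--M\'\i nguez--Shin--White \cite{KMSW} and Chen--Zou \cite{CZ}. Gee and Ta\"\i bi \cite{GT} treated $\GSpin_5$.
\item We know of no published formula that covers the nontempered parameters of all inner forms, or of spin groups of arbitrary rank. The inner forms are needed already for PEL type. The spin groups are needed for Hodge type, because a congruence subgroup of $\mathrm{Spin}$ need not have congruence image in $\SO$.
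\end{itemize}

We neither use nor prove a multiplicity formula for $G$. Let $\sigma$ be a summand of the parameter of $\pi$ whose $\mathrm{SL}_2$-factor has even dimension. We show that a global intertwining operator attached to $\sigma$ has eigenvalue $-1$ on a certain factorizable vector. Otherwise an Eisenstein series on a larger group would have a pole on the unitary axis. The finite part of the operator depends only on $\pi_f$, so $\pi_f$ determines the sign of the archimedean part. The product of these signs gives the parity of the degree.

Reading signs from such operators is the principle of Arthur's intertwining relation \cite{A2}. The residues we use are of the kind studied by M\oe glin \cite{Moe}. The passage from quasi-split groups to inner forms follows Ta\"\i bi \cite{T} and Shin \cite{Sh}. We use the quasi-split results listed above and a vanishing theorem of Gan, Shin and Takanashi \cite{GST}. The inputs \cite{AGI}, \cite{HD} and \cite{GST} are cited as preprints.

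Section \ref{red} deduces the first three theorems from Theorem \ref{thC}, which is proved in Sections \ref{par}--\ref{proof}. The final section says what remains open.

\section{Reduction to Theorem \ref{thC}}\label{red}

\subsection{Motivic Hecke operators}

Let $j$ be the inclusion of $S^K$ in its minimal compactification. We need three facts from \cite[Theorems 0.1 and 0.2, Corollary 0.3, and the comments there]{W}.
\begin{itemize}
\item[(W1)] $\N$ extends to a Chow motive $j_{!*}\N$, whose direct image to the base field is $IM(S^K,\N)$. If the realization of $\N$ lies in one degree, that of $j_{!*}\N$ is its intermediate extension.
\item[(W2)] The functor $j^*$ is full on Chow motives.
\item[(W3)] Every Chow motive extending $\N$ is the sum of $j_{!*}\N$ and a Chow motive supported on the boundary.
\end{itemize}
By the reduction steps of \cite[\S2]{MS}, we may take $\Bbbk=\C$, use complex coefficients, raise the level, and treat one connected component $S=\Gamma\backslash X$. So we may assume that $Y$ is an abelian scheme. Its first homology is the local system of a rational representation $U$ of $\G$. It suffices to treat the Deninger--Murre components $\N=h^b(Y/S)$, which realize to $W=\bigwedge^bU_\C^\vee$. For Theorem \ref{thA} take $U=0$ and $b=0$; then \cite{W} is not needed.

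Let $\gamma\in\G^{\ad}(\Q)^+$. At a deeper level there is a component $S'$ with two finite \'etale maps $p_1,p_2:S'\to S$, induced by $1$ and $\gamma$. Let $u\in\mathrm{End}(U_\C)$ satisfy $ug=\gamma(g)u$ for all $g\in\G$. We get an operator $T(\gamma,u)=p_{1*}u^*p_2^*$ on $\IH^*(S,W)$.

\begin{lemma}\label{hecke}
The operator $T(\gamma,u)$ is induced by an endomorphism of $IM(S,\N)$.
\end{lemma}

\begin{proof}
The possible $u$ form a vector space defined over $\Q$. By Zariski density, $\bigwedge^bu$ is a linear combination of such expressions with $u$ rational. A rational $u$ is a morphism of variations of Hodge structure, hence an element of $\mathrm{Hom}(p_1^*Y,p_2^*Y)\otimes\Q$. It gives a morphism $\N\to p_{2*}p_1^*\N$. We also have the trace $p_{1*}p_1^*\N\to\N$.

The $p_a$ extend to finite maps $\bar p_a$ of minimal compactifications. By (W2), our two morphisms extend to
\[
j_{!*}\N\to\bar p_{2*}j_{!*}p_1^*\N,\qquad \bar p_{1*}j_{!*}p_1^*\N\to j_{!*}\N.
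\]
All these motives realize to intermediate extensions, and a morphism between intermediate extensions is determined on the open part. Taking direct images to $\C$ and composing proves the lemma.
\end{proof}

\subsection{Proof of Theorems \ref{thA} and \ref{thB}}

By the classification of classical groups, there is a product $G$ of restrictions of scalars of groups as in Theorem \ref{thC} with $G^{\ad}=\G^{\ad}$. Theorem \ref{thC} extends at once to such products. The group $G^{\der}$ is simply connected, so it acts on $U$. Extend this action on $U_\C$ to $G(\R)/Z_\infty$, letting the center act by a scalar on each isotypic component. Then each $\gamma\in G(\Q)\cap G(\R)^\circ$ acts by an operator $u$ as above.

For a small open compact $K'\subset G(\A_{\Q,f})$, put $S_G=G(\Q)\backslash G(\A_\Q)/K_\infty K'$. By Chevalley's theorem on units, we may choose $K'$ so that $G(\Q)\cap G(\R)^\circ\cap K'$ lies in $Z_\infty$ times a prescribed congruence subgroup of $G^{\der}(\Q)$. Then the identity component of $S_G$ is a finite cover of $S$, compatibly with $W$. Zucker's conjecture and the Borel--Casselman formula give, as in \cite[\S4]{MS},
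\[
\IH^n(S_G,W)=\bigoplus_\pi\bigl(\pi_f^{K'}\otimes H^n(\mathfrak g,K_\infty;\pi_\infty\otimes W)\bigr)^{m(\pi)}.
\]

We now use the argument of \cite[\S2]{MS}. By Theorem \ref{thC}, the even and odd parts are semisimple Hecke modules without a common constituent. By the density theorem, some Hecke operator acts as $(-1)^{\deg}$. Restrict it to the identity component, and compose with the pullback from $S$ and the normalized trace to $S$. This writes $(-1)^{\deg}$ on $\IH^*(S,W)$ as a linear combination of operators $T(\gamma,u)$. Lemma \ref{hecke} concludes. \qed

\subsection{Proof of Theorem \ref{thT}}

Let $\mathcal T$ be the thick subcategory of geometric motives over $\C$ generated by the Chow motives that satisfy the sign conjecture. By the theory of weight structures, a Chow motive in $\mathcal T$ is a direct factor of a sum of generators (\cite[4.3.2, 5.2.2]{Bo}). So it satisfies the conjecture. Let $\overline Y$ be a smooth projective toroidal compactification of $Y$, with boundary $\partial$. We show by induction on $\dim S^K$ that the compactly supported motives $M_c(\overline Y)$ and $M_c(Y)$ lie in $\mathcal T$.

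Up to quotients by finite groups, the strata of $\partial$ are torus torsors over Kuga varieties over the boundary Shimura varieties of $S^K$ (\cite{P}; see also \cite[\S8]{W}). These are again classical and satisfy $(+)$. The motive $M_c$ of a torus torsor is an iterated extension of twists and shifts of that of its base. Hence $M_c(\partial)\in\mathcal T$. By (W3) and proper base change, $M_c(\overline Y)$ is the sum of $IM(S^K,f_*\mathbf 1_Y)$ and a direct factor of $M_c(\partial)$. It lies in $\mathcal T$ by Theorem \ref{thB}. By localization, so does $M_c(Y)$. \qed

\section{Arthur parameters}\label{par}

\subsection{Notation and statement}

Let $G$ be of type (U), (Sp) or (GS), and let $N$ be the dimension of the standard representation of $\widehat G$. Satake parameters, Langlands parameters and infinitesimal characters are always viewed in $\GL_N$ over $E$. In case (GS) we fix the unitary character $\omega$ by which the central $\A^\times$ acts. In case (Sp) we put $\omega=1$. For a representation $\tau$ of a general linear group, $\tau^*$ is the conjugate dual in case (U), and $\tau^\vee\otimes\omega$ otherwise.

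For $\tau$ unitary cuspidal, $\tau[d]$ is the discrete representation with cuspidal support
\[
\tau\ab^u,\qquad u\in[d]:=\{\tfrac{d-1}2,\tfrac{d-3}2,\dots,\tfrac{1-d}2\}.
\]
A \emph{parameter} is a sum $\psi=\boxplus_j\tau_j[d_j]$ with $\tau_j^*\simeq\tau_j$. Its \emph{support} is the multiset of all the $\tau_j\ab^u$, $u\in[d_j]$. We say that $\pi$ \emph{has parameter} $\psi$ if their infinitesimal characters and almost all their Satake parameters agree. By Jacquet--Shalika, $\pi_f$ then determines $\psi$. We call $\psi$ \emph{regular} if the $\tau_j$ are distinct, except that one character $\chi$ may occur as $\chi[d]\boxplus\chi[1]$ with $d\ge3$ odd.

We recall the Jacquet--Langlands correspondence \cite{BR}. For each $\tau$ there is an integer $k=k(\tau)$, dividing the degree of $D$, such that $\tau[d]$ is $D$-compatible if and only if $k\mid d$. It then corresponds to a discrete representation $\tau[d]^D$ of a general linear group over $D$. This gives each discrete representation exactly once, and multiplicity one holds. The representation $\rho=\tau[k]^D$ is cuspidal, and the constant term gives an embedding
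\begin{equation}\label{speh}
\tau[d]^D\hookrightarrow\rho\ab^{(k-d)/2}\times\rho\ab^{(3k-d)/2}\times\dots\times\rho\ab^{(d-k)/2}.
\end{equation}

Let $v$ be a real place. For $m\in\frac12\Z$, let $\delta_m$ be the character $(z/\bar z)^m$ of $W_\C$ in case (U). In the other cases let it be the induced representation of $W_\R$, and take $m>0$. The letter $\epsilon$ denotes the trivial or the sign character of $W_\R$. If $\phi|_{W_\C}=\bigoplus z^x\bar z^{-y}$, we call the $(x,y)$ the \emph{pairs} of the Langlands parameter $\phi$.

Suppose that each $\tau_{j,v}$ is a sum of representations $\delta_m$ and $\epsilon$. Each constituent $(z/\bar z)^m$ of $\tau_{j,v}|_{W_\C}$ defines a \emph{segment} $m+[d_j]$ with center $m$. The segments partition the infinitesimal character $\Lambda$ of $\psi_v$. Those coming from characters $\epsilon$ are called \emph{middle} segments. Consider the following condition on a representation $\pi_v$ with infinitesimal character $\Lambda$.

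\begin{itemize}
\item[(AJ)] $\pi_v$ is a module $A_{\mathfrak q}(\lambda)$ whose Levi subgroup $L$ is, up to center and isogeny, $L_0\times\prod_\Delta\mathrm U(a_\Delta,b_\Delta)$. Here $\Delta=m+[d]$ runs over the segments of the summands $\delta_m[d]$, and $a_\Delta+b_\Delta=d$. The group $L_0$ is symplectic or orthogonal and accounts for the middle segments. Moreover:
\begin{itemize}
\item[--] the two entries of every pair of $\phi_{\pi_v}$ lie in a common segment;
\item[--] the pairs belonging to $\Delta$ are $(x,2m-x)$ for the $\min(a_\Delta,b_\Delta)$ largest and the $\min(a_\Delta,b_\Delta)$ smallest $x\in\Delta$, and $(x,x)$ for the other $x\in\Delta$;
\item[--] if $\epsilon[d]$ occurs with $d$ even, then $L_0=\SO(d+1-l,l)$ with $l\le d/2$. The corresponding part of $\phi_{\pi_v}$ is the sum of $\epsilon\ab^{\pm x}$ for the $l$ largest $x\in[d]$, and of $\delta_x$ for the other positive $x\in[d]$.
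\end{itemize}
\end{itemize}
The members of an Adams--Johnson packet for $\psi_v$ satisfy (AJ). The three assertions on $\phi_{\pi_v}$ are the description of their Langlands parameters (\cite{AJ}, \cite[Theorem 6.16]{VZ}). The first two of them follow from the form of $L$.

\begin{proposition}\label{param}
Let $\pi$ be a discrete automorphic representation of $G(\A)$.
\begin{itemize}
\item[(i)] $\pi$ has a parameter $\psi$.
\item[(ii)] Suppose that $G$ and $\pi$ are as in Theorem \ref{thC}. Then $\psi$ is regular. At every real place $v$, each $\tau_{j,v}$ is a sum of representations $\delta_m$ and $\epsilon$, and $\pi_v$ satisfies {\rm(AJ)}.
\item[(iii)] In that situation, $k(\tau_j)$ divides $d_j$ whenever $d_j$ is even.
\end{itemize}
\end{proposition}

If $\omega$ is a square, a twist reduces case (GS) to special orthogonal groups. We say that we are in the \emph{spin case} if $\omega$ is not a square. Outside the spin case, weak transfer is known \cite{A2,Mok,Sh}.

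\subsection{Trace formulas, and proof of (i)}

Fix a family $c$ of Satake classes and infinitesimal characters. Let $L_c(G)$ be the trace on the $c$-part of the discrete spectrum. Let $I_c$ and $S_c$ be the $c$-parts of the discrete terms of the invariant and stable trace formulas. We have (\cite{A2,MW2,HD})
\begin{equation}\label{stf}
I_c(G)=\Tran S_c(G^*)+\sum_H\iota(G,H)\Tran S_c(H).
\end{equation}
Here $G^*$ is the quasi-split inner form, and $H$ runs over the proper elliptic endoscopic groups. Each $H$ is a product of two smaller groups, modulo $\GL_1$ in case (GS). Up to the usual twists by characters, $S_c(H)$ is a combination of terms $S_{c_1}(H_1)\otimes S_{c_2}(H_2)$ with $c=c_1+c_2$.

The difference $I_c(G)-L_c(G)$ comes from discrete representations of proper Levi subgroups that are fixed by a regular Weyl element. It vanishes unless $c=2\sigma_1+\dots+2\sigma_l+c_0$, where $l\ge1$, the $\sigma_a\simeq\sigma_a^*$ are discrete, and $c_0$ occurs discretely on a smaller group.

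In the spin case we also use $\GL_N\times\GL_1$, twisted by the pinned automorphism $(g,x)\mapsto(J\,{}^tg^{-1}J^{-1},x\det g)$; see \cite[\S\S2, 4]{GT}. Its stabilized trace formula is
\begin{equation}\label{ttf}
\widetilde I_c=\sum_H\tilde\iota(H)\Tran S_c(H),\qquad\tilde\iota(H)>0.
\end{equation}
The sum is over the quasi-split groups $H=(\GSpin_{2a}\times\GSpin_{2b+1})/\GL_1$ with $2a+2b=N$. We call $H$ \emph{simple} if $ab=0$. The left side vanishes unless $c$ comes from a parameter $\psi$. It is then a multiple of the twisted character of the irreducible representation induced from the $\tau_j[d_j]$, with $\omega$ on $\GL_1$.

We need the following theorem \cite[Theorem 2.17]{GST}, which generalizes \cite[Proposition 3.5.1]{A2}.
\begin{itemize}
\item[(V)] For each $H$ in \eqref{ttf}, let $\Theta_H$ be a stable distribution that is an admissible sum of irreducible characters with nonnegative coefficients. If $\sum_H\Tran\Theta_H=0$, then every $\Theta_H$ is zero.
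\end{itemize}

We show by induction on $N$ that $L_c$, $I_c$ and $S_c$ vanish when $c$ has no parameter. The Levi terms, and the terms attached to products of smaller groups, vanish by induction. So $S_c(G^*)=L_c(G^*)$, and $L_c(G)$ is its transfer. Outside the spin case, $L_c(G^*)=0$ by \cite{A2,Mok}. In the spin case this follows from \eqref{ttf} and (V). This proves (i).

\subsection{Proof of (ii) and (iii)}

\emph{The shape of $\psi$.} The entries of $\Lambda$ lie in $\frac12\Z$ and are congruent modulo $\Z$. They are distinct, except that $0$ may occur twice in the even orthogonal case. The real exponents of $\tau_{j,v}$ therefore lie in $\frac12\Z$. They have absolute value less than $\frac12$, since $\tau_{j,v}$ is unitary and generic, so they vanish. Thus $\tau_{j,v}$ is a sum of representations $\delta_m$ and $\epsilon$.

If $\tau_i=\tau_j$ with $i\ne j$, then their segments overlap. So $\tau_i$ is a character, $d_i$ and $d_j$ are odd, and one of them is $1$. If both were $1$, then $\det\psi_v$ would be $\mathrm{sgn}^{N/2-1}$. But this determinant is the discriminant character of $G$ at $v$, which is $\mathrm{sgn}^{N/2}$ because there is a compact Cartan subgroup. Hence $\psi$ is regular. In particular $I_c=L_c$ for $\psi$ and for all its subsums.

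\medskip
\emph{Unitary, symplectic and odd special orthogonal groups.} Apply the stable multiplicity formula (\cite[Theorem 4.1.2]{A2}, \cite[Theorem 5.1.2]{Mok}). It writes each term of \eqref{stf} as a combination of products of transfers of local stable characters attached to $\psi$. At a real place these stable characters are those of Adams and Johnson, by \cite{AMR}. Their transfers are combinations of members of the Adams--Johnson packet for $\psi_v$, by \cite[Theorem 2.21]{AJ}. This gives (AJ).

In case (U), a place $w$ where $D$ ramifies is split over $F$. There every term is a multiple of the Jacquet--Langlands transfer of $\times_j\tau_{j,w}[d_j]$. This transfer is therefore nonzero. It commutes with induction, so each $\tau_j[d_j]$ is $D$-compatible. This proves (iii), which is automatic in cases (Sp) and (GS) because $k\le2$.

\medskip
\emph{A criterion for {\rm(AJ)}.} There remain the even special orthogonal groups and the spin case. In the spin case each $\tau_j$ has even degree $n_j$, since $\omega^{n_j}$ is the square of its central character. So the characters $\epsilon$ in $\tau_{j,v}$ come in pairs, and any middle segment is $\{0\}$. In both cases, no middle segment has even length.

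Suppose that $x\ge1$ and $x-1$ lie in a common segment. Let $\Lambda_x$ be obtained from $\Lambda$ by replacing $\pm x$ with $\pm(x-1)$. If there is a middle segment of length at least $3$, let also $\Lambda_0$ be obtained by replacing $0,0$ with $1,-1$. Let $T_x$ be the exact functor that tensors with the standard representation of the orthogonal group and projects onto $\Lambda_x$. Consider two conditions on a virtual character at $v$.
\begin{itemize}
\item[(a)] For every irreducible constituent, the two entries of each pair lie in a common segment.
\item[(b)] It is killed by all the $T_x$.
\end{itemize}
We claim that a unitary cohomological $\pi_v$ satisfies (AJ) if and only if it satisfies (a) and (b).

Write $\pi_v=A_{\mathfrak q'}(\lambda)$, where the Levi subgroup $L'$ has no compact simple factor. Let $I'$ be its set of simple roots. Let $I$ be the set of simple roots determined by the segments; it is defined up to the outer automorphism. Each simple factor of $L'$ contributes a pair that joins its two extreme entries, or joins its largest entry to a negative one. So (a) says that $I'\subset I$.

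The $T_x$ are translations to walls. So (b) says that $I$ is contained in the $\tau$-invariant of $\pi_v$. There is one ambiguous case, namely when $0$ and $1$ lie in a non-middle segment. Then $I$ contains one of the two last simple roots, and $T_1\pi_v=0$ says that one of them is in the $\tau$-invariant. We choose $I$ to contain the one in $I'$ if there is one, and otherwise one in the $\tau$-invariant.

It is now clear that (AJ) implies (a) and (b). Conversely, assume (a) and (b), and let $\mathfrak q\supset\mathfrak q'$ have type $I$. The support of $\pi_v$ in the flag variety is the preimage of the closed orbit of $\mathfrak q'$. By (b) it is also the preimage of the closed orbit of $\mathfrak q$. Comparing dimensions shows that the nilradicals of $\mathfrak q$ and $\mathfrak q'$ have the same noncompact part. Hence $\pi_v=A_{\mathfrak q}(\lambda)$, which proves the claim.

\medskip
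\emph{Compatibility with transfer.} The number of pairs $(x,y)$ with $x\ge x_0$ and $y\le y_0$ is the dimension of the intersection of two subspaces on the parameter space of \cite{ABV}. So it is upper semicontinuous, and (a) is an open condition on parameters. The parameter of a standard module lies in the orbit closure of the parameter of each of its constituents \cite[Proposition 1.11]{ABV}. Therefore (a) may equally be tested on the expansion in standard characters. Transfer preserves the parameters of standard characters, by Shelstad's theorem and its twisted version \cite{Me}, together with parabolic induction. So it preserves (a).

On characters, $T_x$ is multiplication by the function $\sum_a(t_a+t_a^{-1})$ of the eigenvalues, followed by projection onto $\Lambda_x$. Both operations commute with transfer. On the twisted group, this function is the twisted trace on $\mathrm{End}(\C^N)$, up to a sign and an additive constant. On a product $H_1\times H_2$ with $\psi=\psi_1\boxplus\psi_2$, the operator $T_x$ acts through the factor that contains the segment concerned. So transfer preserves (b).

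In the spin case, the representation of $\GL_N(\R)$ attached to $\psi_v$ satisfies (a). It also satisfies (b). Indeed, it is obtained by cohomological and parabolic induction from a character of a Levi subalgebra whose blocks are the segments. Tensoring with $\mathrm{End}(\C^N)$ either preserves $\Lambda$, or raises the top of one segment and lowers the bottom of one segment. This never gives $\Lambda_x$, since $x$ is not the bottom of a segment. Thus $\widetilde I_c$ satisfies the twisted forms of (a) and (b).

\medskip
\emph{The induction.} We show that $S_c$ and $L_c$ satisfy (a) and (b) for every subsum $c$ of $\psi$. In the spin case we prove this for even and odd groups together. By (i) and induction on $N$, it holds for the terms attached to products of smaller groups. By \eqref{stf}, it then suffices to treat $L_c(H)$ for $H$ simple and quasi-split. If $\omega$ is a square, this follows from \cite[Theorem 1.5.2]{A2} and \cite{AMR}.

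In the spin case, apply $T_x$ to \eqref{ttf}. The distributions $T_xS_c(H)=T_xL_c(H)$, for $H$ simple, are stable and have nonnegative coefficients. A positive combination of their transfers is zero. So (V) gives (b).

Suppose that (a) fails. Among the parameters at $v$ that violate (a) and occur in some $L_c(H)$, choose one, $\phi$, whose real exponent has maximal norm. Expand everything at $v$ in standard characters. The $\phi$-parts of $S_c(H)$ and $L_c(H)$ agree, and they are stable. By maximality and openness, only constituents with parameter $\phi$ contribute to them. So they have nonnegative coefficients and are not all zero. The $\phi$-part of \eqref{ttf} now contradicts (V).

Thus $L_c(G)$ satisfies (a) and (b). Its coefficients are nonnegative, so each of its constituents does too. This completes the proof of Proposition \ref{param}. \qed

\section{Intertwining operators at the real places}\label{real}

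We use the groups obtained from $G$ by adding hyperbolic planes to $V$. Their Levi subgroups are products of general linear groups over $D$ and a group of the same type as $G$. In case (GS) we use the canonical splitting of \cite[\S2.2]{GT}, which descends to inner forms. Normalized induction is written $\xi\rtimes\Pi$; on parameters it gives $\xi+\Pi+\xi^*$.

In this section we fix a real place. Put $r(s,\phi)=L(s,\phi)/L(s+1,\phi)$. Langlands' normalizing factor for the standard operator $\xi\ab^s\rtimes\Pi\to\xi^*\ab^{-s}\rtimes\Pi$ is
\begin{equation}\label{factor}
r(s,\phi_\xi\otimes\phi_\Pi^\vee)\;r(2s,R\circ\phi_\xi),
\end{equation}
where $R$ is an Asai representation or a twisted symmetric or exterior square. By \cite[Theorem 2.1 and \S3]{A1}, the normalized operators are multiplicative and rational. For tempered data they are unitary on the imaginary axis, and the normalizing factors have no zeros or poles in the open positive chamber.

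The next lemma is well known.

\begin{lemma}\label{lkt}
Let $X$ be an irreducible representation of a Levi subgroup. There is a $K$-type $\mu$ of multiplicity one in $\Ind X$ with the following properties. Every normalized operator on the twists $\Ind X_\lambda$ restricts on $\mu$ to an isomorphism independent of $\lambda$. The constituent of $\Ind X_\lambda$ containing $\mu$ has the Langlands parameter induced from that of $X_\lambda$.
\end{lemma}

\begin{proof}
Embed $X$ as a Langlands subrepresentation in a representation induced from $\delta_\nu$, with $\delta$ in the discrete series. By \cite{V}, the lowest $K$-types of $\Ind\delta_\nu$ have multiplicity one, and the constituents containing them are exactly the Langlands subquotients. One of them occurs in $\Ind X$, as we see by taking $\lambda$ very dominant. Call it $\mu$.

For regular dominant $\nu$, the long operator is nonzero on $\mu$. So each rank one operator is holomorphic and nonzero on $\mu$ in its half-plane of convergence. Its normalization is then holomorphic and nonzero on the closed half-plane, and by inversion on the whole plane. Being rational, it is constant. The general case follows by multiplicativity.
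\end{proof}

We call such a $\mu$ \emph{lowest}. Now let $\psi$ be as in Proposition \ref{param}(ii), let $\tau[d]$ be a summand with $d$ even, and put $\sigma=\tau[d]^D_v$. Its Langlands parameter is that of $\tau_v[d]$ \cite{BR}. Fix an isomorphism $\sigma^*\simeq\sigma$, and a Weyl representative that centralizes the classical factor. For irreducible $\xi$ and $\Pi$, the standard operator
\[
\xi\times\sigma\ab^t\rtimes\Pi\longrightarrow\xi\times\sigma\ab^{-t}\rtimes\Pi
\]
acts on a lowest $K$-type by a scalar $b_\Pi(t)$.

\begin{lemma}\label{scalar}
We have $b_\Pi(t)=\kappa(t)\,r(t,\phi_\sigma\otimes\phi_\Pi^\vee)$. Once the groups and $\omega$ are fixed, the function $\kappa$ does not depend on $\Pi$ or on the lowest $K$-type.
\end{lemma}

\begin{proof}
We must show that the constant by which the normalized operator acts is independent of $\Pi$ and of the $K$-type. As $d$ is even, no exponent of $\sigma$ is zero. So $\sigma$ is the Langlands subrepresentation of $\sigma_1\times\sigma_1^*$, where $\sigma_1$ is induced from the essentially discrete series with negative exponents. The natural isomorphism $(\sigma_1\times\sigma_1^*)^*\simeq\sigma_1\times\sigma_1^*$ restricts to a fixed multiple of the one chosen for $\sigma$.

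By the proof of Lemma \ref{lkt}, we may change the exponents of $\sigma_1$ without changing the constant. Make them generic and purely imaginary, and take $t=0$. Our Weyl element is $w_1^{-1}w_2w_1$, where $w_1$ carries $\sigma_1\times\sigma_1^*\rtimes\Pi$ to $\sigma_1\times\sigma_1\rtimes\Pi$, and $w_2$ exchanges the two copies of $\sigma_1$. On representatives, this identity holds up to an element of the general linear factors and the central $\GL_1$.

The representation $\sigma_1\times\sigma_1$ is irreducible. So the normalized operator of $w_2$ is a scalar, which does not involve $\Pi$. The normalized operators of $w_1$ and $w_1^{-1}$ cancel.
\end{proof}

For a real reductive group $L$, let $q(L)$ be half the dimension of the symmetric space of its derived group. If $\pi_v$ satisfies (AJ), let $q_\tau(\pi_v)$ be the sum of the numbers $q$ for those factors of $L$ that come from $\tau[d]$.

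\begin{lemma}\label{sign}
For small $t>0$, the real number $r(t,\phi_\sigma\otimes\phi_{\pi_v}^\vee)$ has sign $(-1)^{q_\tau(\pi_v)}$, up to a sign depending only on $\psi_v$ and $\tau[d]$.
\end{lemma}

\begin{proof}
Up to a positive constant, a summand $\delta_m[d]$ of $\phi_\sigma$ contributes
\[
\prod_{u\in[d]}\ \prod_{(x,y)}\bigl(t+u+\max(m-x,\,y-m)\bigr)^{-1},
\]
where $(x,y)$ runs over the pairs of $\phi_{\pi_v}$. Pairs that belong to segments other than $\Delta=m+[d]$ give positive factors. Take two entries $m\pm h$ of $\Delta$; then $2h$ is odd. The pairs $(m+h,m+h)$ and $(m-h,m-h)$ give $d-1-2h$ negative factors, an even number. The pairs $(m+h,m-h)$ and $(m-h,m+h)$ give $d-1$ negative factors, an odd number. So the sign is $(-1)^{\min(a_\Delta,b_\Delta)}$. Since $a_\Delta+b_\Delta$ is even, this is $(-1)^{a_\Delta b_\Delta}$, and $a_\Delta b_\Delta=q(\mathrm U(a_\Delta,b_\Delta))$.

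For a summand $\epsilon[d]$, only the middle part of $\phi_{\pi_v}$ can give negative factors. Let $x=\frac{d-1}2-h>0$. The summand $\delta_x$ gives $h$ negative factors. For $\epsilon\ab^x+\epsilon\ab^{-x}$, the product over $u$ telescopes to a positive multiple of
\[
\Gamma\Bigl(\frac{t-h}2\Bigr)\,\Gamma\Bigl(\frac{t-(d-1-h)}2\Bigr).
\]
Its sign is $(-1)^{\lceil h/2\rceil+\lceil(d-1-h)/2\rceil}=(-1)^{d/2}$. Relative to the case $l=0$, the total sign is therefore $-1$ to the power
\[
\sum_{h=0}^{l-1}\Bigl(\frac d2-h\Bigr)=\frac{l(d+1-l)}2=q(\SO(d+1-l,l)).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thC}}\label{proof}

\subsection{Constant terms}

Our reference for Eisenstein series is \cite{MW1}. We use their functional equations, and Langlands' theorem that Eisenstein series and intertwining operators induced from discrete data are holomorphic on the unitary axis \cite[VI.2.1]{MW1}.

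A \emph{word} of an automorphic form is a sequence $(\rho_1\ab^{x_1},\dots,\rho_l\ab^{x_l};\pi_0)$ that occurs in the cuspidal part of its constant term along the stabilizer of some isotropic flag. Here the $\rho_a$ and $\pi_0$ are unitary cuspidal and the $x_a$ are real. Polynomial factors are allowed. In the split even orthogonal case we include both families of flags, and regard a split $\SO_2$ as $\GL_1$. We use three standard facts.
\begin{itemize}
\item[(E1)] A form with unitary central character is square-integrable if and only if $\sum_{a\le b}x_a\deg\rho_a<0$ for every word and every $1\le b\le l$ \cite[I.4.11]{MW1}.
\item[(E2)] The words of an Eisenstein series induced from $\xi\otimes\Pi$ arise as follows. Cut a word of $\xi$ in two, replace the second part by its reversed $*$-dual, and shuffle the two parts with a word of $\Pi$. The corresponding term is given by the intertwining operator that performs this rearrangement \cite[II.1.7]{MW1}.
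\item[(E3)] Let $\rho=\tau[k]^D$ and $\rho'$ be unitary cuspidal. At a real point $x>x'$, the global operator exchanging $\rho\ab^x$ and $\rho'\ab^{x'}$ is holomorphic, except for a simple pole if $\rho'=\rho$ and $x-x'=k$. This follows from the description of the residual spectrum in \cite{BR}.
\end{itemize}

\begin{lemma}\label{words}
Let $\Pi$ be discrete with regular parameter $\Psi$. In any word of $\Pi$, the supports of the entries and of their $*$-duals together form a submultiset of the support of $\Psi$. All the $x_a$ are $\le0$.
\end{lemma}

\begin{proof}
The first assertion follows from Proposition \ref{param}(i) for $\pi_0$, and Jacquet--Shalika. In the support of $\Psi$, nothing with nonzero exponent is repeated, and at most one element is repeated at all. In particular at most one $x_a$ is zero.

Among the permutations of a given word that are words of $\Pi$, choose one with $(x_a)$ lexicographically maximal. Suppose that $x_a<x_{a+1}$, and merge these two general linear factors. By maximality, the resulting form on the merged factor has only the exponent $(x_a,x_{a+1})$. A nonzero central eigenfunction obtained from it is square-integrable modulo the center. By \eqref{speh}, $\rho_a=\rho_{a+1}$, and the supports of the two entries are adjacent intervals.

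Suppose that some exponent is positive, and let $x_b$ be the first one. Since $x_1<0$, either $x_{b-1}<0<x_b$ or $x_{b-2}<x_{b-1}=0<x_b$. In both cases the supports of these entries form a single interval of twists $\tau\ab^u$, $u\in\frac12\Z$, with exponents of both signs. It contains $\tau\ab^u$ and $\tau\ab^{-u}$ for some $u\ne0$. Adding the duals repeats $\tau\ab^u$, a contradiction.
\end{proof}

\subsection{Lengthening a summand}

Let $\pi,\pi'$ be as in Theorem \ref{thC}. They have the same $\omega$ and the same parameter $\psi$. Fix a finite set $\Sigma$ of places, containing the real ones, outside which all the data are unramified and the Satake parameters match.

A \emph{move} replaces a summand $\tau[d]$ with $d\ge2$ by $\tau[d+2k]$, where $k=k(\tau)$. We attach to it
\[
\rho=\tau[k]^D,\qquad s_0=\frac{d+k}2 .
\]
An \emph{extension} of $\pi$ is a discrete representation $\Pi$ of a larger group with the following properties. Its parameter $\Psi$ is obtained from $\psi$ by a sequence of moves, possibly empty. It is unramified and matches $\Psi$ outside $\Sigma$. At each real place, $\phi_{\Pi_v}$ is the sum of $\phi_{\pi_v}$ and of the $\phi_{\rho_v}\ab^{\pm s_0}$ for these moves. The parameter $\Psi$ is again regular.

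Let $\Pi$ be an extension, with $\Psi=\boxplus_j\tau_j[d_j]$. Call a summand $\tau[d]$ \emph{admissible} if $d\ge2$ and every $j$ satisfies $d_j\le d$ or $d_j\ge d+C$. Here $C$ is a large constant depending only on $\Sigma$, $D$ and the $\tau_j$. The gap keeps the $L$-values below away from their critical strips.

For an admissible summand, let $M(s)$ be the global intertwining operator on $\rho\ab^s\rtimes\Pi$. Let $m(s)$ be the product of the factors \eqref{factor} over the real places and the places outside $\Sigma$.

\begin{lemma}\label{pole}
The function $m(s)$ has a simple pole at $s_0$.
\end{lemma}

\begin{proof}
The exponents of $\tau[k]\ab^{s_0}$ are at least $\frac{d+1}2\ge\frac32$. So the factors involving $R$ are finite and nonzero at $s_0$, their Euler products being absolutely convergent.

For the other factors, first replace $\phi_{\rho_v}$ and $\phi_{\Pi_v}$ at the real places by the parameters of $\tau[k]$ and $\Psi$. Let $L'$ denote the completed $L$-function with the finite factors in $\Sigma$ removed. We get
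\[
\prod_j\prod_{b=0}^{k-1}\frac{L'(s-s_0+u_{j,b},\ \tau\times\tau_j^\vee)}{L'(s-s_0+u_{j,b}+d_j,\ \tau\times\tau_j^\vee)},\qquad u_{j,b}=1+b+\frac{d-d_j}2 .
\]
The denominators are finite and nonzero at $s_0$. If $d_j\le d$, then $u_{j,b}\ge1$. By Jacquet--Shalika and Shahidi, these numerators are finite and nonzero, except for a simple pole when $\tau_j[d_j]=\tau[d]$ and $b=0$. If $d_j\ge d+C$, then $u_{j,b}$ is very negative. The completed $L$-function is finite and nonzero there by its functional equation, and so are the finitely many removed factors. So the product has a simple pole.

It remains to see that the replacement does not change the order at a real place. Consider first the parts $\phi_{\pi_v}$ and $\phi_{\psi_v}$. Let $(x',y')$ be a pair of $\rho_v\ab^{s_0}$ or of $\tau_v[k]\ab^{s_0}$. The interval $[y',x']$ contains in its interior a segment of $\psi_v$ of length at least $2$. Against a pair $(x,y)$, the argument of the Gamma factor is at least $\max(x'-x,\,y-y')$. This is positive unless $[y',x']\subset[y,x]$. That inclusion is impossible, because $x$ and $y$ lie in one segment of $\psi_v$. So these parts contribute no zeros or poles in either version.

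Consider next the parts added by moves. By \cite{BR}, $\phi_{\rho_v}$ is the parameter of $\tau_v[k]$, with one exception. If $D_v$ is the Hamilton algebra and $\tau_v$ contains a character $\epsilon$, then $k=2$ and $\epsilon[2]$ is replaced by $\delta_{1/2}$. Earlier moves on the same summand give only positive Gamma arguments. For moves on another summand, at most one of the two summands contains a character at $v$. The two versions then agree, since $L(s,\delta_m\otimes\epsilon[2])=L(s,\delta_m\otimes\delta_{1/2})$ for $m\ge\frac12$.
\end{proof}

At a finite place, choose a section supported in the open Bruhat cell. Its image under the unnormalized operator has a nonzero value at the identity that does not depend on the inducing parameters. We call such a section \emph{open}.

\begin{proposition}\label{residue}
For an admissible summand, the Eisenstein series of $\rho\ab^s\rtimes\Pi$ have at most simple poles at $s_0$, with square-integrable residues. There is an extension $\Pi^+$ of $\pi$ realizing this move, and $\Pi_f^+$ can be chosen in terms of $\Pi_f$ alone.
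\end{proposition}

\begin{proof}
By (E2), the words of the Eisenstein series are words of $\Pi$ with $\rho\ab^s$ or $\rho\ab^{-s}$ inserted. A term of the first kind is obtained by moving $\rho\ab^s$ past entries $\rho_a\ab^{x_a}$ with $x_a\le0$. By (E3), it is holomorphic at $s_0$ unless $\rho_a=\rho$ and $x_a=(d-k)/2$ for some $a$. That would force $k\ge d$. The entry and its dual would then account for $2k\ge2d$ twists of $\tau$. This contradicts Lemma \ref{words}, since $\Psi$ contains at most $d+1$ of them. Polynomial factors only introduce derivatives of the same operators.

So the polar Laurent coefficients at $s_0$ have only words with $\rho\ab^{-s_0}$ inserted. They are square-integrable by (E1). The Casimir eigenvalue has nonzero derivative at $s_0$. A multiple pole would therefore give a Jordan block of the Casimir operator on square-integrable forms, which is impossible.

By Lemma \ref{words}, an entry $\rho\ab^x$ of a word of $\Pi$ has $|x|<s_0$. Hence $\Res M(s)f$ is the part with exponent $\rho\ab^{-s_0}$ of the constant term of the residue. It follows that $M(s)$ has at most a simple pole, and that the image of $\Res M(s)$ is a sum of discrete automorphic representations.

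On vectors unramified outside $\Sigma$, this image is $J_\infty\otimes J_f$. Here $J_f$ is the image of the leading coefficient of the local operators at the finite places of $\Sigma$, so it depends only on $\Pi_f$. Take $f$ open at those places and in a lowest $K$-type at infinity. By Lemmas \ref{lkt} and \ref{pole}, $M(s)f$ has a pole. So $J_\infty$ contains that $K$-type. Take for $\Pi_\infty^+$ the constituent containing it, and take any irreducible summand of $J_f$.
\end{proof}

\subsection{The global sign}

\begin{proposition}\label{key}
Let $\Pi,\Pi'$ be extensions of $\pi,\pi'$ by the same moves, with $\Pi_f\simeq\Pi'_f$. Let $\tau[d]$ be a summand of $\psi$ with $d$ even, which has not been moved and is admissible in $\Psi$. Then
\[
\sum_{v\mid\infty}q_\tau(\pi_v)\equiv\sum_{v\mid\infty}q_\tau(\pi'_v)\pmod2 .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{param}(iii), $\sigma=\tau[d]^D$ exists. Let $\Eis(s,t,f)$ be the Eisenstein series of
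\[
\rho\ab^s\times\sigma\ab^t\rtimes\Pi,
\]
and let $\Eis_1(t,\cdot)$ be that of $\sigma\ab^t\rtimes\Pi$. Let $M_1(s,t)$ and $M_2(t)$ be the operators that change the signs of $s$ and of $t$. We choose their Weyl representatives to centralize the classical factors. This is possible because $\tau$ has even degree in the even orthogonal case. All residues below are taken along $s=s_0$.

\medskip
\emph{Step 1: $\Res\Eis(s,t,f)$ has at most a simple pole at $t=0$.} Let $M_{12}(s-t)$ be the operator exchanging $\rho\ab^s$ and $\sigma\ab^t$. By \eqref{speh} and (E3), it has at most a simple pole at $s-t=s_0$. By the functional equation, $\Eis(s,t,f)$ is the Eisenstein series of
\[
M_{12}(s-t)f\in\sigma\ab^t\rtimes(\rho\ab^s\rtimes\Pi).
\]
Form this series in stages and take the residue in the inner one. By Proposition \ref{residue}, we get an Eisenstein series in $t$ induced from discrete data, applied to a vector with at most a simple pole at $t=0$. The claim follows from holomorphy on the unitary axis.

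\medskip
\emph{Step 2: for a suitable $f$, $\Res M_1(s,t)f$ has a pole of order at least two at $t=0$.} Take $f$ unramified outside $\Sigma$, open for $M_1$ at the finite places of $\Sigma$, and in a lowest $K$-type at infinity. By Lemma \ref{lkt},
\[
M_1(s,t)f=m(s)\,n(s+t)\,n(s-t)\cdot g_\infty\otimes h(s,t).
\]
Here $g_\infty\ne0$ is a fixed vector in the lowest $K$-type. The vector $h(s,t)$ depends only on the finite data and has a nonzero constant coordinate. The function $n(s)$ is the ratio $L'(s)/L'(s+1)$ for $\tau[k]\times\tau[d]^\vee$. It has a simple pole at $s_0$, by the computation in Lemma \ref{pole}.

For generic $t$ the pole of $M_1$ along $s=s_0$ is simple, since $M_1$ is $M(s)$ composed with two exchange operators. So $h(s_0,t)$ is a well-defined meromorphic function of $t$, and
\[
\Res M_1(s,t)f=e(t)\,t^{-2}\,g_\infty\otimes h(s_0,t),\qquad e(0)\ne0,\infty.
\]
This proves the claim. Up to a scalar, the leading coefficient at $t=0$ is $g=g_\infty\otimes g_f$, where $g_f\ne0$ is the leading coefficient of $h(s_0,t)$.

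\medskip
\emph{Step 3: $M_2(0)g=-g$.} Take the constant term of $\Eis(s,t,f)$ along the maximal parabolic subgroup whose general linear factor carries $\rho$. Its part with exponent $\rho\ab^{-s}$ is $\Eis_1(t,M_1(s,t)f)$. By (E2), the other twists of $\rho$ that occur have exponents $s$, $x$ or $x\pm t$, with $|x|<s_0$. These stay away from $-s$ near $(s_0,0)$. So Step 1 shows that $\Eis_1(t,\Res M_1f)$ has at most a simple pole at $t=0$. Since $\Eis_1$ is holomorphic at $0$, Step 2 forces
\[
\Eis_1(0,g)=0 .
\]

Now take the constant term of $\Eis_1(t,g)$ along its inducing parabolic subgroup. It contains $g$ and $M_2(t)g$, with central exponents $t$ and $-t$. In every other term, the general linear factor is filled by initial parts of a word of $\Pi$ and by proper initial parts of the words of $\sigma\ab^{\pm t}$. By (E1) and \eqref{speh}, its central exponent is negative at $t=0$. Hence $g+M_2(0)g=0$.

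\medskip
\emph{Step 4: comparison.} We have
\[
M_2(t)g=\prod_{v\mid\infty}b_{\Pi_v}(t)\cdot g_\infty\otimes M_{2,f}(t)g_f .
\]
The operator $M_{2,f}$ and the vector $g_f$ can be taken to be the same for $\Pi$ and $\Pi'$. Step 3, applied to both, gives
\[
\lim_{t\to0}\ \prod_{v\mid\infty}\frac{b_{\Pi_v}(t)}{b_{\Pi'_v}(t)}=1 .
\]
Apply Lemma \ref{scalar}. The parts of the parameters added by the moves cancel. So this product equals
\[
\prod_{v\mid\infty}\frac{r(t,\phi_{\sigma_v}\otimes\phi_{\pi_v}^\vee)}{r(t,\phi_{\sigma_v}\otimes\phi_{\pi'_v}^\vee)} .
\]
It is therefore positive for small $t>0$, and Lemma \ref{sign} gives the congruence.
\end{proof}

\subsection{End of the proof}

Order the summands of $\psi$ so that $d_1\ge d_2\ge\cdots$, and fix $i$ with $d_i$ even. Put $d_i^+=d_i$. For $j=i-1,\dots,1$, choose $d_j^+\ge\max(d_j,\,d_{j+1}^++C)$ congruent to $d_j$ modulo $2k(\tau_j)$. Lengthen the first summand to $d_1^+$, then the second to $d_2^+$, and so on up to the $(i-1)$-st. Each move is admissible. By Proposition \ref{residue}, we can perform these moves on $\pi$ and $\pi'$ while keeping the finite parts isomorphic. At the end $\tau_i[d_i]$ is admissible. So the congruence of Proposition \ref{key} holds for every summand of $\psi$ with $d_i$ even.

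Let $L_v,L'_v$ be the Levi subgroups of $\pi_v,\pi'_v$ in (AJ). We check that their remaining factors contribute equally to $q$ modulo $2$.
\begin{itemize}
\item For $\mathrm U(a,b)$ with $a+b$ odd, $q=ab$ is even.
\item For $L_0=\Sp(a,b)$ or $\SO(2a,2b)$, $q=2ab$ is even.
\item If $L_0$ is $\Sp(2a,\R)$ or $\SO^*(2a)$, it is determined by $G$ and $\psi_v$.
\end{itemize}
Hence $\sum_vq(L_v)\equiv\sum_vq(L'_v)\pmod2$.

By \cite[Theorem 5.5]{VZ}, a nonzero cohomology of $A_{\mathfrak q}(\lambda)$ with irreducible coefficients is that of the compact dual of $L_v$, shifted by $q(G(F_v))-q(L_v)$. This compact dual has only even cohomology, because $L_v$ has a Cartan subgroup that is compact modulo the center. Therefore
\[
n\equiv\sum_{v\mid\infty}\bigl(q(G(F_v))-q(L_v)\bigr)\equiv\sum_{v\mid\infty}\bigl(q(G(F_v))-q(L'_v)\bigr)\equiv n'\pmod2 .
\]
This proves Theorem \ref{thC}. \qed

\section{Exceptional groups and the K\"unneth conjecture}

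One would like the sign conjecture for every Shimura variety. We have not proved it when there is a factor of type $E_6$, $E_7$ or trialitarian $D_4$. Section \ref{proof} realizes $\GL_n(D)\times G$ as a Levi subgroup for arbitrarily large $n$, and these groups belong to no such tower.

We have not proved the full K\"unneth conjecture either. As Morel and Suh observe, Hecke operators commute with the Lefschetz operator, so they cannot separate a class from its Lefschetz translates. That conjecture needs cycles of another kind.

\end{document}
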